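\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\td}{\operatorname{td}}

\title{Erd\H{o}s and Hadwiger--Nelson Problems for Concrete Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The unit distance problem, the distinct distances problem and the Hadwiger--Nelson problem are well understood for norms that are typical in the sense of Baire category. Those results, however, say nothing about any of the classical norms. We show that for all but countably many $p>1$, any $n$ points in the $\ell_p$-plane span $O(n\log^2 n)$ unit distances and $\Omega(n)$ distinct distances, the latter even from a single point. The first bound is tight up to a logarithmic factor, the second is tight up to a constant factor, and both are false for $p=2$.

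The proofs replace Baire category by valuations on the field of real numbers. Valuations also allow us to determine the Hadwiger--Nelson number of explicit strictly convex norms. For example, it equals $4$ for the norm with unit circle $(1-x^2)(1-y^2)=2/3$, and for similar algebraic norms arbitrarily close to the Euclidean one.
\end{abstract}

\section{Introduction}

How often can one distance occur among $n$ points in the plane, and how few distinct distances can $n$ points determine? Erd\H{o}s \cite{Erdos} asked these questions in 1946. Together with the Hadwiger--Nelson problem, which concerns the chromatic number of the unit distance graph, they are the central problems about distances in discrete geometry. In the Euclidean plane, a suitably scaled square grid has $n^{1+\Omega(1/\log\log n)}$ unit distances and only $O(n/\sqrt{\log n})$ distinct distances. Erd\H{o}s conjectured that there are never more than $n^{1+o(1)}$ unit distances, and this was disproved in 2026 (see \cite{Remarks}). Guth and Katz \cite{GK} proved that there are always $\Omega(n/\log n)$ distinct distances, and de Grey \cite{deGrey} proved that four colors do not suffice to color the plane.

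The same questions make sense for every norm, and a natural aim is to find out which of these phenomena are peculiar to the Euclidean one. Call a property of norms on $\R^d$ \emph{typical} if it fails only on a meagre set of norms. Matou\v{s}ek \cite{Matousek} proved that a typical planar norm allows only $O(n\log n\log\log n)$ unit distances. Alon, Buci\'c and Sauermann \cite{ABS} obtained the bound $\frac d2 n\log_2 n$ in every dimension, which Greilhuber, Schildkraut and Tidor \cite{GST} showed to be asymptotically tight. It is also proved in \cite{ABS} that a typical norm forces $(1-o(1))n$ distinct distances and has chromatic number at most $2^d$. Very recently, Alon, Buci\'c and Davies \cite{ABD} lowered the last bound to $2d$, which is attained on an open set of norms.

These results rest on the fact that the unit vectors of a typical norm satisfy few linear relations over $\Q$. That fact is proved by perturbing the unit ball, so it gives no information about a specified norm, or about a family with finitely many parameters. In particular it leaves untouched the most familiar family of all,
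\[
 \|(x,y)\|_p=\bigl(|x|^p+|y|^p\bigr)^{1/p},\qquad 1<p<\infty .
\]
We write $\ell_p^2$ for the plane with this norm. For no $p\neq2$ are we aware of a better bound on unit distances than $O(n^{4/3})$, which holds for all strictly convex norms \cite{SST,Szekely}. For distinct distances, we know of the bound $\Omega(n^{4/5})$ of Garibaldi \cite{Garibaldi} and its improvement to $\Omega(n^{6/7-\varepsilon})$ for integers $p>2$ by AlQady et al.\ \cite{AlQady}.

We show that the unit distance conjecture, although false for $p=2$, holds in a strong form for almost every $p$.

\begin{thm}\label{thm:unit}
For all but countably many $p>1$, every set of $n$ points in $\ell_p^2$ spans $O(n\log^2 n)$ unit distances.
\end{thm}

For the same values of $p$ we solve the distinct distances problem, including its pinned version, up to a constant factor.

\begin{thm}\label{thm:distinct}
For all but countably many $p>1$, every set of $n\ge2$ points in $\ell_p^2$ contains a point from which there are at least $n/2560$ distinct distances to the other points.
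\end{thm}

Equally spaced points on a line show that the order of magnitude in Theorem~\ref{thm:distinct} is correct. The grid shows that both theorems fail for $p=2$, so some exceptional set is needed.

One might hope to prove these theorems by showing that almost every $\ell_p$-norm obeys the bounds known for typical norms. This turns out to be false for every $p$.

\begin{thm}\label{thm:lower}
For every $1<p<\infty$ and all sufficiently large $n$, some set of $n$ points in $\ell_p^2$ spans
\[
 \Omega\left(n\log n\cdot\frac{\log\log n}{\log\log\log n}\right)
\]
unit distances.
\end{thm}

The difference is already visible in the linear relations. For a typical planar norm, a $\Q$-subspace of $\R^2$ of dimension $r$ contains $O(r)$ unit vectors \cite{ABS}. We determine the corresponding order of magnitude for $\ell_p^2$.

\begin{thm}\label{thm:rank}
For all but countably many $p>1$, the largest number of unit vectors of $\ell_p^2$ in a $\Q$-subspace of dimension $r$ is $\Theta(r\log r)$.
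\end{thm}

Our only deep input is a theorem of Bays, Kirby and Wilkie \cite{BKW} from transcendence theory. We convert it into a pair of valuations $\alpha,\beta$ on $\R$ such that the length $t$ of any coordinate difference in our point set can be recovered from $\alpha(t)$ and $\beta(t^p)$. The first valuation controls the subtraction of coordinates, and the second controls the addition in $|x|^p+|y|^p$. What remains is a counting argument in ultrametric spaces.

\subsection{The Hadwiger--Nelson problem for algebraic norms}

Write $\chi(\|\cdot\|)$ for the least number of colors in a coloring of $\R^d$ with no two points of the same color at distance one. Chilakamarri \cite{Chilakamarri} proved that $\chi\ge4$ for every planar norm, with equality when the unit ball is a parallelogram or a hexagon. Several other regular polygons need at least five colors; see \cite{Wong} for recent results. Robertson asked for the exact value for some strictly convex norm (see \cite[Problem 5]{Chilakamarri}). The results of \cite{ABS,ABD} give such norms through the Baire category theorem. Valuations give examples that can be written down.

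For $0<t<1$, let $\|\cdot\|_{(t)}$ be the norm on $\R^d$ with unit ball
\[
 B_t=\Bigl\{\mathbf x\in(-1,1)^d:\ \prod_{i=1}^d(1-x_i^2)\ge t\Bigr\}.
\]
Since $\sum_i\log(1-x_i^2)$ is analytic and strictly concave, this norm is smooth and strictly convex. The ball $B_t$ tends to a cube as $t\to0$, and $B_t/\sqrt{1-t}$ tends to the Euclidean ball as $t\to1$.

\begin{thm}\label{thm:color}
Let $t\in(0,1)$ be transcendental, or a fraction with even numerator and odd denominator. Then $\chi(\|\cdot\|_{(t)})\le2^d$. In particular, $\chi(\|\cdot\|_{(t)})=4$ when $d=2$.
\end{thm}

As far as we know, these are the first explicit strictly convex norms whose Hadwiger--Nelson number has been determined. Taking $t=2k/(2k+1)$ and rescaling gives quartic curves with rational coefficients which converge to the circle, and for each of which four colors suffice. In higher dimensions an exponential bound is unavoidable here, because the theorem of Frankl and Wilson \cite{FW} applies to every norm that is invariant under permuting the coordinates.

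\section{Upper bounds on repeated distances}

\subsection{Preliminaries}

From now on logarithms are in base $2$, and $\td$ denotes transcendence degree over $\Q$. Positive reals $y_1,\dots,y_k$ are \emph{multiplicatively independent} if $\prod_i y_i^{n_i}=1$ with $n_i\in\Z$ forces all $n_i=0$. We call $p$ \emph{generic} if
\begin{equation}\label{eq:generic}
 \td\Q(y_1,\dots,y_k,y_1^p,\dots,y_k^p)\ge k
\end{equation}
for every $k$ and all multiplicatively independent $y_1,\dots,y_k>0$.

\begin{prop}[Bays--Kirby--Wilkie]\label{prop:BKW}
All but countably many real numbers are generic.
\end{prop}

Indeed, \cite[Theorem 1.1]{BKW} proves \eqref{eq:generic}, even with the transcendence degree taken over $\Q(p)$, whenever $p$ is exponentially transcendental, and all but countably many reals have this property. We prove Theorems~\ref{thm:unit}, \ref{thm:distinct} and~\ref{thm:rank} for every generic $p>1$.

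A \emph{valuation} on a field $K$ is a homomorphism $\nu$ from $K^*$ to an ordered abelian group, extended by $\nu(0)=\infty$, such that $\nu(x+y)\ge\min\{\nu(x),\nu(y)\}$. It follows that $\nu(-x)=\nu(x)$, and that equality holds in this inequality whenever $\nu(x)\ne\nu(y)$. We use two forms of Chevalley's extension theorem; see \cite[Section 3.1]{EP}.

\begin{prop}\label{prop:chevalley}
Let $K$ be a field. Every valuation on a subfield of $K$ extends to $K$, possibly with a larger group of values. Also, if $R$ is a subring of $K$ and $\mathfrak p$ is a prime ideal of $R$, then some valuation on $K$ is nonnegative on $R$ and positive on $\mathfrak p$.
\end{prop}

The next lemma is a version of the heavy path decomposition of Sleator and Tarjan \cite{ST}. It says that the valuation of a difference can usually be found on a short list belonging to one of the two numbers.

\begin{lem}\label{lem:lists}
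Let $\nu$ be a valuation on $\R$, let $x_1,\dots,x_N$ be reals, not necessarily distinct, and let $s$ be a positive integer. There are sets $L_1,\dots,L_N$, each consisting of at most $s$ valuations of nonzero differences of these numbers, with the following property. The number of pairs $\{i,j\}$ with $x_i\ne x_j$ and
\[
 \nu(x_i-x_j)\notin L_i\cup L_j
\]
is at most $2^{-s}N^2$, and it is zero if $s\ge\log N$.
\end{lem}

\begin{proof}
For a value $h\ne\infty$, put
\[
 B_i(h)=\{j:\nu(x_i-x_j)\ge h\},\qquad B_i^+(h)=\{j:\nu(x_i-x_j)>h\}.
\]
Both sets contain $i$. Call $h$ \emph{light for $i$} if $|B_i^+(h)|\le|B_i(h)|/2$. Such an $h$ is the valuation of a nonzero difference. If $h_1<h_2<\cdots$ are the light values for $i$, then $B_i(h_{m+1})\subseteq B_i^+(h_m)$, and so $|B_i(h_{m+1})|\le2^{-m}N$. Let $L_i$ consist of the $s$ smallest light values, or all of them if there are fewer.

Suppose $x_i\ne x_j$ and let $h=\nu(x_i-x_j)$. The sets $B_i^+(h)$ and $B_j^+(h)$ are disjoint subsets of $B_i(h)=B_j(h)$. Hence $h$ is light for one of the two indices, say $i$. If $h\notin L_i$, then $j\in B_i(h_{s+1})$, which leaves at most $2^{-s}N$ choices of $j$ for each $i$. If $s\ge\log N$ there are none, since $B_i(h_{s+1})$ would contain both $i$ and $j$.
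\end{proof}

\subsection{Counting the distances}

Here we prove our upper bounds, assuming the following lemma. Its proof occupies the next subsection.

\begin{lem}\label{lem:valuations}
Let $p$ be generic and let $\Gamma$ be a finitely generated multiplicative group of positive reals. There are valuations $\alpha$ and $\beta$ on $\R$, both vanishing on $\Q^*$, such that the map
\[
 \gamma\longmapsto\bigl(\alpha(\gamma),\beta(\gamma^p)\bigr)
\]
is injective on $\Gamma$.
\end{lem}

Fix such $\Gamma$, $\alpha$ and $\beta$. We call $\alpha(t)$ the \emph{level} of $t$, and we call a vector $\mathbf t=(t_1,t_2)$ \emph{admissible} if $|t_1|,|t_2|\in\Gamma$. A \emph{clue} is a triple $(i,j,\theta)$, where $i\in\{1,2\}$, $j\in\alpha(\Gamma)$ and $\theta$ is a value of $\beta$. An admissible vector $\mathbf t$ \emph{fits} this clue if
\[
 \alpha(t_i)=j\qquad\text{and}\qquad
 \beta\left(\frac{|t_i|^p}{|t_1|^p+|t_2|^p}\right)=\theta .
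\]
This does not depend on the signs of the coordinates.

\begin{lem}\label{lem:clues}
At most four admissible vectors of a given $\ell_p$-length fit a given clue. Moreover, there are positive reals $w_j$, for $j\in\alpha(\Gamma)$, such that every admissible vector whose coordinates have levels $j$ and $k$ satisfies at least one of the following.
\begin{enumerate}
\item[\textup{(i)}] It fits $(1,j,0)$ or $(2,k,0)$.
\item[\textup{(ii)}] It fits both $(1,j,\beta(w_j)-h)$ and $(2,k,\beta(w_k)-h)$, where $h=\beta(w_j+w_k)$.
\end{enumerate}
\end{lem}

\begin{proof}
The length of $\mathbf t$ and a clue $(i,j,\theta)$ that it fits determine $\alpha(|t_i|)$ and $\beta(|t_i|^p)$. By Lemma~\ref{lem:valuations} they determine $|t_i|$, and the length then determines the absolute value of the other coordinate. This proves the first assertion.

Write $\varphi(\gamma)=\beta(\gamma^p)$ and $\Gamma_0=\{\gamma\in\Gamma:\alpha(\gamma)=0\}$. The homomorphism $\varphi$ is injective on $\Gamma_0$. Fix a set $D$ of representatives for the cosets of $\varphi(\Gamma_0)$ in $\varphi(\Gamma)$. The elements of $\Gamma$ of level $j$ form a coset of $\Gamma_0$, which $\varphi$ maps bijectively onto a coset of $\varphi(\Gamma_0)$. So exactly one element $g_j$ of level $j$ has $\varphi(g_j)\in D$. Set $w_j=g_j^p$.

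Now let $\mathbf t$ be admissible with levels $j,k$, and write $|t_1|=\mu g_j$ and $|t_2|=\mu'g_k$ with $\mu,\mu'\in\Gamma_0$. If $\beta(|t_1|^p)\ne\beta(|t_2|^p)$, then the smaller of the two equals $\beta(|t_1|^p+|t_2|^p)$, and (i) holds.

Otherwise $\varphi(\mu)+\varphi(g_j)=\varphi(\mu')+\varphi(g_k)$. Then $\varphi(g_j)$ and $\varphi(g_k)$ are members of $D$ in the same coset, so they are equal. Hence $\varphi(\mu)=\varphi(\mu')$, and so $\mu=\mu'$. Therefore
\[
 \frac{|t_1|^p}{|t_1|^p+|t_2|^p}=\frac{w_j}{w_j+w_k},\qquad
 \frac{|t_2|^p}{|t_1|^p+|t_2|^p}=\frac{w_k}{w_j+w_k},
\]
which gives (ii).
\end{proof}

Our plan is to give every point a short list of clues, so that almost every pair of points fits a clue held by one of them. Lemma~\ref{lem:lists} lets us guess the two levels. In case (ii) we must also guess $h$. Since $w_j+w_k$ is the difference of $w_j$ and $-w_k$, the same lemma does this too.

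\begin{prop}\label{prop:assign}
Let $p>1$ be generic, let $\Pcal$ be a set of $n$ points in $\ell_p^2$, and let $s$ be a positive integer. After discarding at most $3\cdot2^{-s}n^2$ pairs of points, one can assign every remaining pair to one of its two points so that no point is assigned more than $40s^2$ pairs of the same length.
\end{prop}

\begin{proof}
Let $\Gamma$ be generated by the absolute values of the nonzero coordinate differences in $\Pcal$, and take $\alpha$, $\beta$ and the numbers $w_j$ as above.

Apply Lemma~\ref{lem:lists}, with valuation $\alpha$ and parameter $s$, to the first coordinates of the points, and again to the second coordinates. This gives every point $P$ two lists $X(P)$ and $Y(P)$ of at most $s$ levels each.

Next form a sequence of at most $2sn$ reals. It has an entry $w_j$, indexed by $(P,1,j)$, for every $j\in X(P)$, and an entry $-w_k$, indexed by $(P,2,k)$, for every $k\in Y(P)$. Apply Lemma~\ref{lem:lists} to this sequence, with valuation $\beta$ and parameter $3s$, to obtain lists $H(P,1,j)$ and $H(P,2,k)$. The number of exceptional pairs of entries is at most
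\[
 2^{-3s}(2sn)^2\le2^{-s}n^2,
\]
because $4s^2\le4^s$ for every positive integer $s$.

Give the point $P$ the following clues, for all $j\in X(P)$ and $k\in Y(P)$:
\begin{enumerate}
\item[(a)] $(1,j,0)$ and $(2,k,0)$;
\item[(b)] $(1,j,\beta(w_j)-\beta(w_j+w_k))$;
\item[(c)] $(1,j,\beta(w_j)-h)$ for $h\in H(P,1,j)$, and $(2,k,\beta(w_k)-h)$ for $h\in H(P,2,k)$.
\end{enumerate}
In (a) and (c), the clues involving $j$ are included even if $Y(P)$ is empty, and vice versa. In total $P$ holds at most $2s+s^2+6s^2\le9s^2$ clues.

Discard a pair $\{P,Q\}$ if it is exceptional in one of the first two applications of Lemma~\ref{lem:lists}, or if an entry of $P$ and an entry of $Q$ form an exceptional pair in the third. At most $3\cdot2^{-s}n^2$ pairs are discarded.

Consider a remaining pair $\{P,Q\}$ which is neither horizontal nor vertical. The vector $P-Q$ is admissible; let $j,k$ be its levels. There are $P_1,P_2\in\{P,Q\}$ with $j\in X(P_1)$ and $k\in Y(P_2)$. We check that $P-Q$ fits a clue held by $P_1$ or $P_2$.

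In case (i) of Lemma~\ref{lem:clues}, it fits a clue of type (a). In case (ii) with $P_1=P_2$, it fits a clue of type (b). In case (ii) with $P_1\ne P_2$, the entries $w_j$ and $-w_k$ indexed by $(P_1,1,j)$ and $(P_2,2,k)$ are distinct, as they have opposite signs, and they do not form an exceptional pair. Hence
\[
 \beta(w_j+w_k)\in H(P_1,1,j)\cup H(P_2,2,k),
\]
and $P-Q$ fits a clue of type (c).

Assign each such pair to a point holding a clue that it fits, and assign the remaining horizontal and vertical pairs arbitrarily. By Lemma~\ref{lem:clues}, a point receives at most $4\cdot9s^2$ pairs of a given length in the first way. It receives at most $4$ in the second, for a total of at most $40s^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Let $n\ge2$ and apply Proposition~\ref{prop:assign} with $s=\lceil2\log n\rceil$. At most three pairs are discarded, so there are at most $40s^2n+3$ unit distances.
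\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:distinct}]
We may assume $n\ge8$. Apply Proposition~\ref{prop:assign} with $s=4$. At least $\binom n2-\frac{3}{16}n^2\ge\frac14n^2$ pairs remain, so some point is assigned at least $n/4$ of them. No length occurs more than $640$ times among these pairs, so they have at least $n/2560$ distinct lengths.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:rank}]
Consider finitely many unit vectors with nonzero coordinates in a $\Q$-subspace of dimension $r$, and let $\Gamma$ be generated by the absolute values of their coordinates. Since $\alpha$ vanishes on $\Q^*$, nonzero reals of distinct levels are linearly independent over $\Q$. Hence the first coordinates have at most $r$ levels $j$, and the second coordinates have at most $r$ levels $k$.

Apply Lemma~\ref{lem:lists} to the corresponding numbers $w_j$ and $-w_k$, with valuation $\beta$ and $s=\lceil\log 2r\rceil$. No pair is exceptional, so by Lemma~\ref{lem:clues} each of our vectors fits one of at most $2r(s+1)$ clues. Including the unit vectors on the axes, the subspace contains at most $8r(s+1)+4$ unit vectors.
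\end{proof}

\subsection{The auxiliary valuation lemma}

It remains to prove Lemma~\ref{lem:valuations}. Suppose that $\gamma_1,\dots,\gamma_m$ is a basis of $\Gamma$. If the ratios $\gamma_i^p/\gamma_i$ were algebraically independent, we could prescribe their valuations freely and take $\alpha=\beta$. They need not be, but we show that they become independent once the numerators are moved into general position by a field automorphism.

The argument uses differentials in the manner of Ax \cite{Ax}. It is close in spirit to Debarre's results \cite{Debarre} on sums of subvarieties of abelian varieties, and to the study of power functions by Zilber \cite{Zilber}.

For a subfield $F$ of $\C$, let $\Omega_F$ be the complex vector space of differentials of $\C$ over $F$. It is generated by symbols $dz$, for $z\in\C$, subject to the sum and product rules and to $dz=0$ for $z\in F$. Recall that complex numbers are algebraically independent over $\Q$ if and only if their differentials are linearly independent in $\Omega_\Q$. So for $Z\subseteq\C$, the span of $\{dz:z\in Z\}$ in $\Omega_\Q$ has dimension $\td\Q(Z)$. We need one more standard fact \cite[Proposition 4]{Rosenlicht}.

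\begin{prop}[Ax, Rosenlicht]\label{prop:rosenlicht}
Let $F$ be a subfield of $\C$, let $c_1,\dots,c_k\in F$ be linearly independent over $\Q$, and let $z_1,\dots,z_k\in\C^*$. If $\sum_i c_i\,dz_i/z_i=0$ in $\Omega_F$, then every $z_i$ is algebraic over $F$.
\end{prop}

\begin{proof}[Proof of Lemma~\ref{lem:valuations}]
Let $K_1=\Q(\gamma:\gamma\in\Gamma)$ and $K_2=\Q(\gamma^p:\gamma\in\Gamma)$. Both fields are finitely generated. Choose an automorphism $\sigma$ of $\C$ that sends a transcendence basis of $K_2$ to numbers which are algebraically independent over $K_1$. Let $V_1$ and $V_2$ be the subspaces of $\Omega_\Q$ spanned by the differentials of the elements of $K_1$ and of $\sigma(K_2)$, respectively. By the choice of $\sigma$,
\begin{equation}\label{eq:direct}
 V_1\cap V_2=\{0\}.
\end{equation}
Define a homomorphism $\tau:\Gamma\to\C^*$ by $\tau(\gamma)=\sigma(\gamma^p)/\gamma$.

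\medskip
\noindent\textbf{Claim.} If $\gamma_1,\dots,\gamma_k\in\Gamma$ are multiplicatively independent, then $\tau(\gamma_1),\dots,\tau(\gamma_k)$ are algebraically independent over $\Q$.

\medskip
Take a counterexample with $k$ as small as possible. Write $\tau_i=\tau(\gamma_i)$ and $F=\Q(\tau_1,\dots,\tau_k)$, so that $\td F<k$. Let $G$ be a nonzero rational polynomial of least degree vanishing at $(\tau_1,\dots,\tau_k)$. Differentiating this equation gives
\begin{equation}\label{eq:relation}
 \sum_{i=1}^k c_i\frac{d\tau_i}{\tau_i}=0\quad\text{in }\Omega_\Q,
\end{equation}
where the numbers $c_i=\tau_i\,\partial_iG(\tau_1,\dots,\tau_k)$ lie in $F$ and are not all zero.

We first show that the $c_i$ are linearly independent over $\Q$. If not, the additive group they generate has a basis $c_1',\dots,c_\ell'$ with $1\le\ell<k$. Write $c_i=\sum_j n_{ij}c_j'$, where the integer matrix $(n_{ij})$ has rank $\ell$. The numbers $\gamma_j'=\prod_i\gamma_i^{n_{ij}}$ are then multiplicatively independent, and \eqref{eq:relation} becomes
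\[
 \sum_{j=1}^{\ell}c_j'\,\frac{d\tau(\gamma_j')}{\tau(\gamma_j')}=0.
\]
So the $\tau(\gamma_j')$ are algebraically dependent, contrary to the minimality of $k$.

Next, by the definition of $\tau$, equation \eqref{eq:relation} says that
\[
 \sum_{i=1}^k c_i\frac{d\gamma_i}{\gamma_i}
 =\sum_{i=1}^k c_i\frac{d\sigma(\gamma_i^p)}{\sigma(\gamma_i^p)}.
\]
The left side lies in $V_1$ and the right side in $V_2$, so both vanish by \eqref{eq:direct}. In particular, the left side vanishes in the quotient $\Omega_F$ of $\Omega_\Q$. By Proposition~\ref{prop:rosenlicht}, every $\gamma_i$ is algebraic over $F$, and hence so is every $\sigma(\gamma_i^p)=\gamma_i\tau_i$. Using \eqref{eq:direct} once more, and then the genericity of $p$, we get
\begin{align*}
 \td F&\ge\td\Q\bigl(\gamma_1,\dots,\gamma_k,\sigma(\gamma_1^p),\dots,\sigma(\gamma_k^p)\bigr)\\
 &=\td\Q(\gamma_1,\dots,\gamma_k)+\td\Q(\gamma_1^p,\dots,\gamma_k^p)\\
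 &\ge\td\Q(\gamma_1,\dots,\gamma_k,\gamma_1^p,\dots,\gamma_k^p)\ge k.
\end{align*}
This contradiction proves the claim.

\medskip
The group $\Gamma$ is finitely generated and torsion-free, so it has a basis $\gamma_1,\dots,\gamma_m$. By the claim, $\Q[\tau(\gamma_1),\dots,\tau(\gamma_m)]$ is a polynomial ring. Send each of its nonzero elements to the lexicographically least exponent vector in $\Z^m$ among its monomials. This defines a valuation on the field of fractions, which vanishes on $\Q^*$. Extend it to a valuation $\nu$ on $\C$ by Proposition~\ref{prop:chevalley}. By construction, $\nu\circ\tau$ is injective on $\Gamma$.

Let $\alpha$ and $\beta$ be the restrictions to $\R$ of $\nu$ and $\nu\circ\sigma$. Both vanish on $\Q^*$, and
\[
 \beta(\gamma^p)-\alpha(\gamma)=\nu(\tau(\gamma))
\]
determines $\gamma\in\Gamma$, as required.
\end{proof}

\section{Lower bounds in every \texorpdfstring{$\ell_p$}{lp}-plane}

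In this section $1<p<\infty$ is arbitrary. We first find many unit vectors in a group with few generators. We then take a generalized arithmetic progression in this group, as in the lower bound constructions of \cite{ABS,GST}.

\subsection{Many unit vectors with few generators}

If $u+v$ is the $p$-th power of a rational number, then a rational multiple of $(u^{1/p},v^{1/p})$ is a unit vector. We arrange many such sums along the edges of a hypercube.

\begin{lem}\label{lem:cube}
Let $k\ge2$ and $M=\lceil8pk^2\rceil$. There are a set $E$ of at most $2^{k+2}$ vectors and at least $k2^{k-1}$ unit vectors of $\ell_p^2$ in the open positive quadrant, each of the form $c(\mathbf g+\mathbf g')$ with distinct $\mathbf g,\mathbf g'\in E$ and an integer $1\le c\le M$.
\end{lem}

\begin{proof}
For $1\le i\le k$, put $\mu_i=(1-i/M)^{-p}$ and $\delta_i=\mu_i-1$. Bernoulli's inequality gives $(1-i/M)^p\ge1-1/(8k)$, so $0<\delta_i\le1/(4k)$.

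Let $\Sigma\subset[0,1/4]$ be the set of subset sums of $\delta_1,\dots,\delta_k$, and let $\Sigma_i$ be the set of sums of subsets that omit the index $i$. Since $\Sigma=\Sigma_i\cup(\Sigma_i+\delta_i)$, we have $|\Sigma_i|\ge|\Sigma|/2$. Choose a set $T\subset(0,1/2)$ of $\lceil2^k/|\Sigma|\rceil$ numbers that are algebraically independent over $\Q(\mu_1,\dots,\mu_k)$. Put $W=T+\Sigma$ and $W_i=T+\Sigma_i$. Then
\[
 W\subset(0,1),\qquad 2^k\le|W|\le2^{k+1},\qquad |W_i|\ge2^{k-1},\qquad W_i+\delta_i\subseteq W.
\]
Let $E$ consist of the vectors
\[
 \mathbf g_w=\frac1M\bigl(w^{1/p},0\bigr),\qquad
 \mathbf g_w'=\frac1M\bigl(0,(1-w)^{1/p}\bigr)\qquad(w\in W).
\]
For $1\le i\le k$ and $w\in W_i$, define $\mathbf u_{i,w}=(M-i)(\mathbf g_{w+\delta_i}+\mathbf g_w')$. This is a unit vector, since
\[
 \|\mathbf u_{i,w}\|_p^p=\frac{(w+\delta_i)+(1-w)}{\mu_i}=1.
\]
The $p$-th power of its second coordinate is $(1-w)/\mu_i$. By the choice of $T$, this number determines $\mu_i$, and hence $i$ and $w$. So these unit vectors are distinct, and there are at least $k2^{k-1}$ of them.
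\end{proof}

Taking $k=\lfloor\log r\rfloor-2$ proves the lower bound in Theorem~\ref{thm:rank}.

\subsection{Completing the construction}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given $n$, let $k$ be the largest integer for which $(2M)^{2^{k+2}}\le n$, where $M=\lceil8pk^2\rceil$. For large $n$ we have $\log n=\Theta(2^k\log k)$, and so
\begin{equation}\label{eq:k}
 k2^k=\Theta\left(\log n\cdot\frac{\log\log n}{\log\log\log n}\right).
\end{equation}
With $E$ as in Lemma~\ref{lem:cube}, let $S$ be the set of all sums $\sum_{\mathbf g\in E}n_{\mathbf g}\mathbf g$ with integers $0\le n_{\mathbf g}<2M$. Then $|S|\le n$.

Fix one of the unit vectors $\mathbf u=c(\mathbf g+\mathbf g')$ from the lemma, and let $S'\subseteq S$ be the set of sums with $n_{\mathbf g},n_{\mathbf g'}<M$. Four translates of $S'$ cover $S$, so $|S'|\ge|S|/4$. Also $S'+\mathbf u\subseteq S$. Hence at least $|S|/4$ pairs of points of $S$ differ by $\mathbf u$. Our unit vectors all lie in one open quadrant, so different vectors give different pairs. Thus $S$ spans at least $k2^{k-3}|S|$ unit distances.

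Take $\lfloor n/|S|\rfloor$ disjoint translates of $S$, which contain at least $n/2$ points, and add arbitrary points to reach $n$. The resulting set spans at least $k2^{k-4}n$ unit distances, and \eqref{eq:k} completes the proof.
\end{proof}

\section{Coloring algebraic norms}

The use of $2$-adic valuations on $\R$ to color the plane goes back to Monsky's theorem on dissections of a square \cite{Monsky}. Reduction modulo a prime has also been used to color the Euclidean plane over $\Q$ and over various number fields; see \cite{Woodall,Madore}. We observe that for suitable hypersurfaces it colors all of $\R^d$ at once.

\begin{prop}\label{prop:reduction}
Let $F\in\R[x_1,\dots,x_d]$ have degree at most $m$ in each variable, and let $R$ be the subring of $\R$ generated by $1$ and the coefficients of $F$. Suppose that some ring homomorphism $R\to\F_2$ takes $F$ to $\prod_{i=1}^d(1+x_i)^m$. Then $\R^d$ can be colored with $2^d$ colors so that any two points whose difference is a zero of $F$ have different colors.
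\end{prop}

\begin{proof}
By Proposition~\ref{prop:chevalley}, there is a valuation $\nu$ on $\R$ which is positive on the kernel of the homomorphism. Then $\nu(2)>0$, and all coefficients of
\[
 G=F-\prod_{i=1}^d(1+x_i)^m
\]
have positive valuation.

We claim that every zero $\mathbf x$ of $F$ has a coordinate with $\nu(1+x_i)>0$. Suppose not. Then $\nu(1+x_i)=\min\{0,\nu(x_i)\}$ for every $i$. So every monomial of degree at most $m$ in each variable has valuation at least $h=m\sum_i\nu(1+x_i)$ at $\mathbf x$, and therefore $\nu(G(\mathbf x))>h$. On the other hand, $G(\mathbf x)=-\prod_i(1+x_i)^m$ has valuation exactly $h$, a contradiction.

The additive group $\mathfrak m=\{x\in\R:\nu(x)>0\}$ contains $2$ but not $1$. Adding $1$ is thus an involution without fixed points on the set of cosets of $\mathfrak m$. Choose $f:\R\to\{0,1\}$ which is constant on each coset and satisfies $f(x+1)\ne f(x)$. Give the point $\mathbf a\in\R^d$ the color $(f(a_1),\dots,f(a_d))$. If $F(\mathbf a-\mathbf b)=0$, then by the claim $a_i+1$ and $b_i$ lie in the same coset for some $i$, and so $f(a_i)\ne f(b_i)$.
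\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Every unit vector is a zero of $F=\prod_i(1-x_i^2)-t$. Under either assumption on $t$, there is a ring homomorphism $\Z[t]\to\F_2$ with $t\mapsto0$. It takes $F$ to $\prod_i(1+x_i)^2$, so Proposition~\ref{prop:reduction} applies with $m=2$. For $d=2$, the matching lower bound is Chilakamarri's theorem \cite{Chilakamarri} that every planar norm needs at least four colors.
\end{proof}

\noindent\textbf{Remark.} Consider the space of polynomials with $F(-\mathbf x)=F(\mathbf x)$ and degree at most $2m$ in each variable. For Lebesgue almost every member, the free coefficients are algebraically independent, so they can be sent to those of $\prod_i(1+x_i^2)^m$ in $\F_2$. Hence for almost every such $F$, any norm whose unit sphere lies in the zero set of $F$ has $\chi\le2^d$. This is a measure-theoretic counterpart of the bound in \cite{ABS}.

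\section{Concluding remarks}

The exceptional set in Theorems~\ref{thm:unit} and~\ref{thm:distinct} is countable, but we cannot name a value of $p$ outside it. No rational $p$ is generic, so our method does not apply to, say, $\ell_3^2$ or $\ell_4^2$.

A factor of slightly less than $\log n$ separates Theorems~\ref{thm:unit} and~\ref{thm:lower}. The second logarithm in the upper bound comes from case (ii) of Lemma~\ref{lem:clues}, and a small change of the unit ball removes this case. Let $p>1$ be generic and $t\in(0,1)$ rational, and consider the norm with unit circle
\[
 (1-|x|^p)(1-|y|^p)=t,\qquad |x|,|y|<1.
\]
With $u=|x|^p$ and $v=|y|^p$ the equation reads $u+v-uv=1-t$. If $u,v\ne0$ and neither has $\beta$-value zero, then exactly one of the four terms has the least valuation, which is impossible. So a unit vector off the axes has a coordinate whose level determines the vector up to signs. Lemma~\ref{lem:lists} now bounds the number of unit distances by $8n\lceil\log n\rceil+2n$. By \cite{GST} this is the least order of magnitude possible for any planar norm.

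We have not determined the Hadwiger--Nelson number of any $\ell_p^2$ with $1<p<\infty$. The colorings in \cite{ABS,ABD} split the unit directions into a bounded number of rationally independent sets, and Lemma~\ref{lem:cube} shows that this cannot be done for an $\ell_p$-norm. We also leave open the question raised in \cite{ABD} of whether a typical norm on $\R^d$ has chromatic number exactly $2d$, and we do not know an algebraic norm whose chromatic number is linear in $d$.

Finally, Lemma~\ref{lem:valuations} does not involve the dimension, whereas Lemma~\ref{lem:clues} relies on the norm having only two terms. It would be interesting to decide whether, for generic $p$ and every fixed $d$, any $n$ points in $\ell_p^d$ determine $\Omega(n)$ distinct distances.

\begin{thebibliography}{99}
\small

\bibitem{Remarks} N.~Alon, T.~F.~Bloom, W.~T.~Gowers, D.~Litt, W.~Sawin, A.~Shankar, J.~Tsimerman, V.~Wang and M.~M.~Wood, \emph{Remarks on the disproof of the unit distance conjecture}, preprint, 2026.

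\bibitem{ABD} N.~Alon, M.~Buci\'c and J.~Davies, \emph{Hadwiger--Nelson problem for typical norms}, arXiv:2609.36220.

\bibitem{ABS} N.~Alon, M.~Buci\'c and L.~Sauermann, \emph{Unit and distinct distances in typical norms}, Geom. Funct. Anal. \textbf{35} (2025), 1--42.

\bibitem{AlQady} M.~AlQady et al., \emph{Distinct distances with $\ell_p$ metrics}, Comput. Geom. \textbf{100} (2022).

\bibitem{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem{BKW} M.~Bays, J.~Kirby and A.~J.~Wilkie, \emph{A Schanuel property for exponentially transcendental powers}, Bull. Lond. Math. Soc. \textbf{42} (2010), 917--922.

\bibitem{Chilakamarri} K.~B.~Chilakamarri, \emph{Unit-distance graphs in Minkowski metric spaces}, Geom. Dedicata \textbf{37} (1991), 345--356.

\bibitem{Debarre} O.~Debarre, \emph{Fulton--Hansen and Barth--Lefschetz theorems for subvarieties of abelian varieties}, J. Reine Angew. Math. \textbf{467} (1995), 187--197.

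\bibitem{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem{Erdos} P.~Erd\H{o}s, \emph{On sets of distances of $n$ points}, Amer. Math. Monthly \textbf{53} (1946), 248--250.

\bibitem{FW} P.~Frankl and R.~M.~Wilson, \emph{Intersection theorems with geometric consequences}, Combinatorica \textbf{1} (1981), 357--368.

\bibitem{Garibaldi} J.~Garibaldi, \emph{Erd\H{o}s distance problem for convex metrics}, Ph.D. thesis, UCLA, 2004.

\bibitem{GST} J.~Greilhuber, C.~Schildkraut and J.~Tidor, \emph{More unit distances in arbitrary norms}, arXiv:2410.07557.

\bibitem{deGrey} A.~D.~N.~J.~de~Grey, \emph{The chromatic number of the plane is at least 5}, Geombinatorics \textbf{28} (2018), 18--31.

\bibitem{GK} L.~Guth and N.~H.~Katz, \emph{On the Erd\H{o}s distinct distances problem in the plane}, Ann. of Math. \textbf{181} (2015), 155--190.

\bibitem{Madore} D.~A.~Madore, \emph{The Hadwiger--Nelson problem over certain fields}, arXiv:1509.07023.

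\bibitem{Matousek} J.~Matou\v{s}ek, \emph{The number of unit distances is almost linear for most norms}, Adv. Math. \textbf{226} (2011), 2618--2628.

\bibitem{Monsky} P.~Monsky, \emph{On dividing a square into triangles}, Amer. Math. Monthly \textbf{77} (1970), 161--164.

\bibitem{Rosenlicht} M.~Rosenlicht, \emph{On Liouville's theory of elementary functions}, Pacific J. Math. \textbf{65} (1976), 485--492.

\bibitem{ST} D.~D.~Sleator and R.~E.~Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. \textbf{26} (1983), 362--391.

\bibitem{SST} J.~Spencer, E.~Szemer\'edi and W.~T.~Trotter, \emph{Unit distances in the Euclidean plane}, in: Graph theory and combinatorics, Academic Press, 1984, 293--303.

\bibitem{Szekely} L.~A.~Sz\'ekely, \emph{Crossing numbers and hard Erd\H{o}s problems in discrete geometry}, Combin. Probab. Comput. \textbf{6} (1997), 353--358.

\bibitem{Wong} K.~T.~Wong, \emph{The chromatic number of the Minkowski plane with a regular 14-, 16-, 18-, 20-, 22- or 24-gon as unit ball is at least five}, arXiv:2611.35035.

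\bibitem{Woodall} D.~R.~Woodall, \emph{Distances realized by sets covering the plane}, J. Combin. Theory Ser. A \textbf{14} (1973), 187--200.

\bibitem{Zilber} B.~Zilber, \emph{Raising to powers in algebraically closed fields}, J. Math. Log. \textbf{3} (2003), 217--238.

\end{thebibliography}

\end{document}
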